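\documentclass[11pt]{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]

\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\WFA}{WF_A}
\DeclareMathOperator{\dist}{dist}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbf{R}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\be}[1]{\begin{equation}\label{#1}}
\newcommand{\ee}{\end{equation}}
\renewcommand{\d}{\mathrm{d}}
\renewcommand{\i}{\mathrm{i}}

\title[Uniqueness and non-uniqueness for the light ray transform]{The light ray transform:\\ support theorems without convexity\\ and non-uniqueness for smooth metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

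\begin{document}

\begin{abstract}
We prove a support theorem for the weighted light ray transform on analytic globally hyperbolic spacetimes which needs no convex foliation and allows conjugate points. It implies injectivity on compactly supported distributions whenever the Cauchy surfaces are not compact. Analyticity cannot be replaced by smoothness: in any dimension $1+n\ge3$, every smooth Lorentzian metric has arbitrarily small compactly supported perturbations for which the unweighted transform has an infinite dimensional kernel in $C_0^\infty$.
\end{abstract}
\maketitle

\section{Introduction}
Consider a connected Lorentzian manifold $(M,g)$ of dimension $1+n$, $n\ge2$, and signature $(-,+,\dots,+)$. The light ray transform with weight $\kappa$ assigns to a function $f$ the integrals
\be{1.1}
L_\kappa f(\gamma)=\int\kappa(\gamma(s),\dot\gamma(s))f(\gamma(s))\,\d s
\ee
over the affinely parameterized null geodesics $\gamma$. The weight is positively homogeneous of degree zero in the velocity. We write $L$, or $L_g$, if $\kappa=1$. Boundary measurements for the wave equation determine the light ray transform of a time dependent potential \cite{SY}, which is the main reason to ask whether $L_\kappa$ is injective.

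For the Minkowski metric, injectivity of $L$ goes back to \cite{S89}. The later results that we know of are of two kinds. Those of the first kind use a timelike symmetry to pass to a ray transform on a spatial slice; see \cite{FIKO} for product metrics and \cite{FIO,OPS} for stationary ones. Those of the second kind assume analyticity. Stefanov \cite[Theorem~2.2]{S17} proved a support theorem for analytic $g$ and $\kappa$ in regions foliated by timelike surfaces that are strictly convex in the lightlike directions. Mazzucchelli, Salo and Tzou \cite{MST} extended it to analytic double fibration transforms. They also showed that convexity of the leaves can be traded for absence of conjugate points on rays tangent to them. Conjugate points are a real difficulty, because singularities at such points can cancel when $n=2$ \cite{LOSU}. Furthermore, timelike singularities are invisible and the inversion is unstable \cite{BMO}, so none of these theorems can be perturbed. To our knowledge, injectivity has remained undecided even for small smooth perturbations of the Minkowski metric.

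We examine both hypotheses of Stefanov's theorem, the foliation and the analyticity. The first one can be removed: on every analytic globally hyperbolic spacetime with non-compact Cauchy surfaces, $L_\kappa$ is injective on $\mathcal E'(M)$ for every analytic non-vanishing weight. This follows from a support theorem for the rays issued from an open set. The second one cannot be removed, even for $\kappa=1$, in the presence of the foliation, and arbitrarily close to the Minkowski metric. This holds for all $n\ge2$, although the problem is formally overdetermined for $n\ge3$. The Riemannian situation is different: there, a strictly convex foliation gives injectivity for smooth metrics in dimensions three and higher, by the theorem of Uhlmann and Vasy \cite{UV}. The closest earlier examples of non-uniqueness seem to be those of Boman \cite{Boman} and of Goncharov and Novikov \cite{GN}. They concern straight lines and a specially designed weight, which depends on both the point and the direction. We use no weight, and change the metric by means of a single function of the point.

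In the analytic case, we rely on the microlocal regularity theorem of \cite{MST}, and on the microlocal Holmgren theorem, as in \cite{BQ,S17}. The new point is the choice of the ray. We move the vertex of a light cone until the cone first touches $\supp f$. The touching ray is achronal up to its last point in $\supp f$, so the relevant part of it has no conjugate points. This property of first arrivals is classical \cite{HE}, and was used for other inverse problems in \cite{KLU}. The contact is in a lightlike codirection, about which the microlocal theorem says nothing. To get around this, we slide thin timelike tubes, adapting the argument given in \cite{S17} for the Minkowski spacetime.

The mechanism in the smooth case can be seen from a formal computation. Take $g=-\d t^2+c^{-2}\d x^2$ and
\[
c=1+\eps\cos\lambda\phi,\qquad f=2\eps^{-1}c^2a(x)\cos\lambda\phi,\qquad \phi=Rt-\omega\cdot x,
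\]
where $|\omega|=1$, $R>1$, and $\lambda$ is large. Since $\d\phi$ is timelike, the term of order $\eps^{-1}$ averages out along each light ray. The ray oscillates with the metric, however, and this resonates with $f$. What remains, per unit time, for a ray with direction $(1,\theta)$, is $a(x)\K(R,\omega\cdot\theta)$, where
\be{K}
\K(R,\mu)=1+\frac{1-\mu^2}{(R-\mu)^2}.
\ee
Sums of such expressions approximate any function of $(x,\theta)$. We can therefore start with some function and cancel its light ray transform, with increasing accuracy, in a sequence of thin time layers. Producing a low frequency correction from products of high frequency waves, and iterating with smoothing, are ideas of Nash \cite{Nash}. We keep different waves from interacting by giving them disjoint supports in time, a device known in convex integration, see, e.g., \cite{CL}.

Two questions are not addressed here. Our injectivity theorem requires $\supp f$ to be bounded in time, so it says nothing about the geodesic X-ray transform on non-trapping Riemannian manifolds. We also do not decide what happens in the Gevrey classes.

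\section{Main results}
\subsection{Support theorems on analytic spacetimes}
Let $(M,g)$ be globally hyperbolic. By \cite{BS}, we can write $M=\R\times\Sigma$ smoothly, where the level sets of the first coordinate $t$ are spacelike Cauchy surfaces and $\partial_t$ is timelike and future pointing. We denote the causal and the chronological future and past by $J^\pm$ and $I^\pm$. We will use the following standard facts, see \cite{HE}. The relation $q\in I^+(p)$ is open and the relation $q\in J^+(p)$ is closed. If $K$ is compact, so are $J^+(K)\cap\{t\le C\}$ and $J^-(K)\cap\{t\ge C\}$. Along a future inextendible causal curve, $t$ increases to $+\infty$.

We identify the null geodesics on a fixed interval with their initial data. The map $(\gamma,s)\mapsto\gamma(s)$ is a submersion. Hence, for $f\in\mathcal D'(M)$, formula \eqref{1.1} defines a distribution near every compact null segment whose endpoints are not in $\supp f$. In the next two theorems, the hypotheses and the facts above reduce the integration, locally uniformly, to such segments.

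\begin{theorem}\label{thm_supp}
Let $(M,g)$ be analytic and globally hyperbolic, and let $\kappa$ be analytic and non-vanishing. Let $f\in\mathcal D'(M)$, and let $V$ be a connected open set disjoint from $\supp f$ such that

(i) $J^+(p)\cap\supp f$ is compact for every $p\in V$,

(ii) $J^+(p)\cap\supp f$ is empty for some $p\in V$.

\noindent
If $L_\kappa f=0$ on the future inextendible null half-geodesics issued from the points of $V$, then $f=0$ in the open set $J^+(V)$.
\end{theorem}

No larger set is possible in the conclusion, since the data depend only on the restriction of $f$ to $J^+(V)$. For complete data, we get the following.

\begin{theorem}\label{thm_inj}
Let $(M,g)$ and $\kappa$ be as in Theorem~\ref{thm_supp}. Let $f\in\mathcal D'(M)$, let $t$ be bounded on $K=\supp f$, and let $L_\kappa f=0$ on all maximal null geodesics. Then either $f=0$, or $J^+(K)\cup J^-(K)=M$.

In particular, if the Cauchy surfaces of $M$ are not compact, then $L_\kappa$ is injective on $\mathcal E'(M)$.
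\end{theorem}

The second alternative does occur, and non-compactness is needed. If $g=-\d t^2+h(x)$ on $\R\times\Sigma$ with $\Sigma$ compact, then $L$ annihilates each $f(t)\in C_0^\infty(\R)$ with zero integral.

\subsection{Smooth metrics}
No causality assumption is needed for our next result. We use the Whitney $C^\infty$ topology on metrics.

\begin{theorem}\label{thm_smooth}
Let $(M,g)$ be a smooth Lorentzian manifold of dimension $1+n\ge3$, and let $\Omega\subset M$ be open and non-empty. Every neighborhood of $g$ contains a smooth metric $\tilde g$, equal to $g$ outside a compact subset of $\Omega$, such that $L_{\tilde g}f=0$ for all $f$ in an infinite dimensional subspace of $C_0^\infty(\Omega)$.

If $g$ is the Minkowski metric, one can take $\tilde g=-\d t^2+c(t,x)^{-2}\d x^2$ with $c-1\in C_0^\infty(\Omega)$.
\end{theorem}

These functions are supported in a small coordinate box, and their integrals vanish over each passage of a null geodesic through it. Thus trapping plays no role in the statement.

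Take the Minkowski metric and a ball $\Omega$ away from the axis $x=0$. If $c$ is close to $1$ in $C^2$, the cylinders $|x|=\text{const.}$ remain timelike and strictly lightlike-convex. Hence \cite[Theorem~2.2]{S17} is false for smooth metrics, and so are Theorems~\ref{thm_supp} and \ref{thm_inj}. Such metrics are nevertheless exceptional.

\begin{corollary}\label{cor}
Let $\mathcal G$ be the space of the smooth globally hyperbolic metrics on $M$ with non-compact Cauchy surfaces. The metrics for which $L_g$ is injective on $\mathcal E'(M)$ form a dense $G_\delta$ subset of $\mathcal G$. The metrics for which $L_g$ is not injective on $C_0^\infty(M)$ are dense as well.
\end{corollary}

\section{The analytic case}
In this section, $g$ and $\kappa$ are analytic, $\kappa$ does not vanish, $f\in\mathcal D'(M)$, and $K=\supp f$.

\subsection{A local support theorem}
We need two known results. The first one is \cite[Theorem~1.5]{MST} in the case of the light ray transform, applied in a tubular neighborhood of the ray to $f$ times a cutoff equal to one near the ray. For short rays, see also \cite{S17}.

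\begin{lemma}[\cite{MST}]\label{lemma_MST}
Let $\gamma:[a,b]\to M$ be an injective null geodesic with no pair of conjugate points and with endpoints outside $K$. If $L_\kappa f=0$ near $\gamma$, then the analytic wave front set $\WFA(f)$ contains no spacelike covector conormal to $\gamma$.
\end{lemma}

The second one is the microlocal Holmgren theorem \cite[Theorem~8.5.6]{H}: if $z\in K$ and $f$ vanishes near $z$ on one side of a $C^2$ hypersurface through $z$, then the conormals to that hypersurface at $z$ belong to $\WFA(f)$.

The next proposition does not require global hyperbolicity.

\begin{proposition}\label{pr_local}
Let $\gamma_0:[a,b]\to M$ satisfy the assumptions of Lemma~\ref{lemma_MST}, including $L_\kappa f=0$ near $\gamma_0$. If $\gamma_0$ is a limit of null geodesics on $[a,b]$ which do not meet $K$, then $\gamma_0$ does not meet $K$.
\end{proposition}

\begin{proof}
The assumptions of Lemma~\ref{lemma_MST} hold for all null geodesics close to $\gamma_0$. Therefore, the compact set $\dot\gamma_0([a,b])$ has a neighborhood $\mathcal W_0$ in $TM$ such that no spacelike covector in $\WFA(f)$ annihilates a null vector in $\mathcal W_0$.

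We claim that for a smaller neighborhood $\mathcal W$,
\be{claim}
\text{no covector in $\WFA(f)$ annihilates a timelike vector in $\mathcal W$.}
\ee
Fix a continuous field of spacelike hyperplanes near $\gamma_0$. Let $v$ be timelike and let $\zeta(v)=0$, $\zeta\ne0$. Then $\zeta$ is spacelike. Since $n\ge2$, the chosen hyperplane contains a unit vector $v'$ with $\zeta(v')=0$. The polynomial
\[
g(v+\alpha v',v+\alpha v')=\alpha^2+2\alpha g(v,v')+g(v,v)
\]
has a real root with $|\alpha|\le|g(v,v)|^{1/2}$. If $v$ is close to $\dot\gamma_0([a,b])$, then $g(v,v)$ is small. So $v+\alpha v'$ is a null vector in $\mathcal W_0$ annihilated by $\zeta$, which proves \eqref{claim}.

Assume now that $\gamma_0$ meets $K$. Choose smooth coordinates $(s,y)$ near $\gamma_0$ in which $\gamma_0(s)=(s,0)$. The geodesics close to $\gamma_0$, slightly extended, are graphs over $a\le s\le b$. By the hypothesis, and since $K$ is closed, there are timelike geodesics arbitrarily close to $\gamma_0$ which miss $K$. There are also such geodesics which meet $K$: tilt $\dot\gamma_0$ at a point of $K$. The function $g(v,v)$ on $TM$ has non-zero differential at $\dot\gamma_0(a)$, so that vector has arbitrarily small neighborhoods whose timelike parts are connected. We obtain a continuous family of timelike graphs $y=y_\tau(s)$, $0\le\tau\le1$, as $C^1$ close to $\gamma_0$ as we wish, such that the first one misses $K$ and the last one meets it.

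By compactness, there is $r>0$ with the following properties. All curves
\be{curves}
s\mapsto(s,y_\tau(s)+y'),\qquad |y'|\le r,\quad 0\le\tau\le1,
\ee
are timelike, have velocities in $\mathcal W$, and have endpoints outside $K$. Moreover, those with $\tau=0$ miss $K$. Let $\tau_0>0$ be the least $\tau$ for which the closed tube $|y-y_\tau(s)|\le r$, $a\le s\le b$, meets $K$, and let $z$ be a common point. By minimality, the interior of this tube misses $K$. Thus $z$ lies on its lateral boundary, away from the ends. By the microlocal Holmgren theorem, the conormals to the tube at $z$ are in $\WFA(f)$. They annihilate the velocity of the curve \eqref{curves} through $z$, contrary to \eqref{claim}.
\end{proof}

\begin{remark}
Proposition~\ref{pr_local} also gives \cite[Theorem~2.2]{S17}. Take the first leaf of the foliation that touches $K$, and a short null segment tangent to it at a point of contact. By strict convexity, that segment is a limit of segments tangent to earlier leaves and missing $K$.
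\end{remark}

\subsection{Proofs of the support theorems}

\begin{proof}[Proof of Theorem~\ref{thm_supp}]
We must show that $V_1=\{p\in V;\;J^+(p)\cap K\ne\emptyset\}$ is empty. For $p\in V$, choose $p^-\in V\cap I^-(p)$. Then
\be{pminus}
J^+(p')\cap K\subset J^+(p^-)\cap K\quad\text{for all $p'$ near $p$,}
\ee
and the right-hand side is compact. Since the causal relation is closed, $V_1$ is closed in $V$. By (ii), $V_1\ne V$. Suppose that $V_1\ne\emptyset$. As $V$ is connected, some $p\in V_1$ is a limit of points $p_j\in V\setminus V_1$. Each point of $I^+(p)$ lies in $I^+(p_j)$ for large $j$, hence
\be{achronal}
I^+(p)\cap K=\emptyset.
\ee

A point of $J^+(p)\setminus I^+(p)$ is joined to $p$ by a null geodesic \cite[Proposition~4.5.10]{HE}. Thus some future inextendible null geodesic $\gamma$ with $\gamma(0)=p$ meets $K$. By (i), the set of the parameters $s\ge0$ with $\gamma(s)\in K$ is compact. Let $s_->0$ and $s_+$ be its minimum and maximum, and fix $a\in(0,s_-)$.

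There are no conjugate points on $\gamma|_{[a,s_+]}$. Indeed, suppose that $\gamma(s_1)$ and $\gamma(s_2)$ are conjugate, $a\le s_1<s_2\le s_+$. Then the segment from $\gamma(s_2)$ back to $p$ has an interior point conjugate to its initial point. By \cite[Proposition~4.5.12]{HE}, its endpoints can be joined by a timelike curve. It follows that $\gamma(s_+)\in I^+(p)$, which contradicts \eqref{achronal}. Absence of conjugate points is an open condition, so it also holds for $\gamma_0=\gamma|_{[a,b]}$ with some $b>s_+$. This segment is injective because $t$ increases along it, and its endpoints are not in $K$.

Next, $L_\kappa f=0$ near $\gamma_0$. To see this, choose $b'>b$ so that $t(\gamma(b'))$ exceeds the maximum of $t$ on $J^+(p^-)\cap K$. A null geodesic close to $\gamma_0$ extends to $[0,b']$, starts in $V$, and misses $K$ on $[0,a]\cup[b,b']$. By \eqref{pminus}, it misses $K$ for $s>b'$ too. So the integral over $[a,b]$ equals the one over the whole half-geodesic, which is zero.

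Finally, $\gamma_0$ is a limit of segments of null geodesics issued from the points $p_j$, and these miss $K$. By Proposition~\ref{pr_local}, $\gamma_0$ misses $K$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_inj}]
Let $|t|\le C$ on $K$. Then $J^\pm(p)\cap K$ is compact for every $p$. The argument following \eqref{pminus}, with time reversed, shows that $V=M\setminus J^+(K)$ is open. This set contains the connected set $\{t<-C\}$, and it contains $J^-(p)$ whenever it contains $p$. Hence $V$ is connected, and $J^+(V)=M$. Moreover, the past halves of the null geodesics through the points of $V$ miss $K$, so $L_\kappa f$ vanishes on their future halves. If some point lies outside $J^+(K)\cup J^-(K)$, then condition (ii) holds, and Theorem~\ref{thm_supp} yields $f=0$.

If $K$ is compact, then $J^+(K)\cup J^-(K)$ intersects $\{t=0\}$ in a compact set. This proves the last statement.
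\end{proof}

\section{The smooth case}
\subsection{Reduction to a transport equation}\label{sec_setup}
Choose semigeodesic coordinates $(t,x)$ centered at a point of $\Omega$, so that $g=-\d t^2+h(t,x)$. We can assume that $x$ are normal coordinates for $h(0,\cdot)$. For a small fixed $r_0>0$, set
\[
\psi(t,x,\omega)=-\dist_{h(t,\cdot)}(x,r_0\omega),\qquad\omega\in S^{n-1}.
\]
Then $\psi_x(0,0,\omega)=\omega$. Hence for $(t,x)$ near the origin, $\psi$ is smooth and $\omega\mapsto\psi_x(t,x,\omega)$ is a diffeomorphism of $S^{n-1}$ onto the unit cosphere of $h(t,x)$.

Write $B_r=\{|x|<r\}$. After a dilation of $x$, all this holds in a neighborhood of a box $[-T,T]\times\bar B_4\subset\Omega$. We take $T\le1$ so small that a curve of $h$-speed at most $2$ moves by less than $1/2$ in time $2T$. We also extend $h$ to all $x\in\R^n$ so that it is Euclidean for large $x$.

The new metric will be $\tilde g=-\d t^2+c^{-2}h$ with $1/2\le c(t,x)\le2$. Put $\rho(t,x,\xi)=|\xi|_h$ and $H_p=p_\xi\cdot\partial_x-p_x\cdot\partial_\xi$. Parameterized by $t$, the null geodesics of $\tilde g$ lift to the integral curves of
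\[
X_c=\partial_t+H_{c\rho},
\]
and the affine parameter satisfies $\d s=\d t/(c\rho)$. We write $X$ for $X_1$. Let $f\in C_0^\infty((-T,T)\times B_3)$, and let $u$ solve
\be{transport}
X_cu=\frac f{c\rho}
\ee
with $u(-T)=0$. A null geodesic through $\supp f$ crosses the box from bottom to top, and the integral of $f$ over this passage is a value of $u(T)$. Our goal is therefore to achieve $u(T)=0$.

All functions of $\xi$ below are positively homogeneous, and we estimate them on the annulus $1\le|\xi|\le2$. Let $\mathcal H_r$ be the space of the real smooth functions $e(x,\xi)$, $\xi\ne0$, which are homogeneous of degree $-1$ and vanish for $|x|\ge r$. Denote their $H^k$ norms by $\|e\|_k$, and set
\[
\|e\|_{k,\Lambda}=\sum_{j=0}^k\Lambda^{-j}\|e\|_j.
\]
The main step is to cancel, within one thin layer, the frequencies of $e$ that are below $\Lambda$.

\begin{proposition}\label{pr_layer}
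There are constants $A,\Lambda_0,C_k\ge1$ and functions $m_k(\Lambda)=O(\Lambda^{-\infty})$, $k=0,1,\dots$, with the following property. For all $\Lambda\ge\Lambda_0$ and $t_0\in[0,T/2]$, there exist $t_1\in(t_0,t_0+1/\Lambda]$ and a real $b\in C_0^\infty((t_0,t_1)\times B_4)$, with
\be{b_est}
\|b\|_{C^k}\le C_k\Lambda^{Ak},
\ee
for which the next statement holds.

Let $0<\eps\le\Lambda^{-A}$, $c=1+\eps b$, and $e\in\mathcal H_r$, $1\le r\le2$. Then there is a real $f\in C_0^\infty((t_0,t_1)\times B_3)$ such that the solution of \eqref{transport} with $u(t_0)=e$ satisfies $u(t_1)\in\mathcal H_{r+2/\Lambda}$, and for all $k$,
\begin{align}
\|f\|_{C^k}&\le C_k\eps^{-1}\Lambda^{A(k+1)}\|e\|_0,\label{f_est}\\
\|u(t_1)\|_{k,\Lambda}&\le C_k\Lambda^{-k}\|e\|_k+\big(C_k\Lambda^{-1}+\eps^{-1}m_k(\Lambda)\big)\|e\|_0.\label{u_est}
\end{align}
\end{proposition}

We prove this in the next two subsections. There, $\Lambda$ is large and, by scaling, $\|e\|_0=1$. All constants are independent of $\Lambda$, $t_0$, $r$, $e$, $\eps$, and of the indices $\ell$ and $i$ used below. For a function $a$ independent of $t$ and a quantity $P>0$, we write $a\in S(P)$ if
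\[
|\partial^\alpha a|\le C_\alpha P\Lambda^{|\alpha|}\quad\text{for all $\alpha$.}
\]
If such an $a(x,\xi)$ vanishes for $x\notin B_4$, then $\|a\|_{k,\Lambda}\le C_kP$.

\subsection{Decomposition of the data}
By the Funk--Hecke theorem, the integral operator on $S^{n-1}$ with kernel $\K(R,\theta\cdot\vartheta)$, see \eqref{K}, acts on the spherical harmonics of degree $\ell$ as multiplication by a number $\nu_\ell(R)$.

\begin{lemma}\label{lemma_eig}
There are $c_0>0$ and $R_\ell\in(1,2]$, $\ell\ge0$, such that $R_\ell\ge1+\ell^{-2}$ for large $\ell$, and $|\nu_\ell(R_\ell)|\ge c_0(1+\ell)^{1-n}$ for all $\ell$.
\end{lemma}

\begin{proof}
Observe that $\K=\partial_R\big[(R^2-1)/(R-\mu)\big]$. Hence $\nu_\ell=\mathcal B_\ell'$, where $\mathcal B_\ell(R)$ is the eigenvalue for the kernel $(R^2-1)/(R-\mu)$. By the Funk--Hecke and Rodrigues formulas \cite[Chapter~2]{AH}, the eigenvalue for a smooth kernel $F(\mu)$ is
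\[
\frac{c_n}{2^\ell\,\Gamma(\ell+\frac{n-1}2)}\int_{-1}^1F^{(\ell)}(\mu)(1-\mu^2)^{\ell+\frac{n-3}2}\,\d\mu
\]
with a constant $c_n>0$. Therefore,
\[
\mathcal B_\ell(R)=\frac{c_n\,\ell!}{\Gamma(\ell+\frac{n-1}2)}\int_{-1}^1\frac{R^2-1}{R-\mu}\left[\frac{1-\mu^2}{2(R-\mu)}\right]^\ell(1-\mu^2)^{\frac{n-3}2}\,\d\mu.
\]
For large $\ell$, the factor in front is comparable to $\ell^{(3-n)/2}$. If $R=2$, the square bracket is at most $1/2$, so $\mathcal B_\ell(2)$ decays exponentially. If $R=1+\ell^{-2}$, keep only the interval $1/\ell\le1-\mu\le2/\ell$. There, the square bracket is at least $(\ell-1)/(\ell+1)$, and $(R^2-1)/(R-\mu)\ge1/(2\ell)$. This gives $\mathcal B_\ell(1+\ell^{-2})\ge\ell^{1-n}/C$. The mean value theorem now provides $R_\ell$ for all large $\ell$.

For each of the finitely many remaining $\ell$, the function $\mathcal B_\ell$ is positive and tends to $0$ as $R\to1$, by dominated convergence. So $\nu_\ell$ is not identically zero on $(1,2]$.
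\end{proof}

In the rest of this subsection, $t=t_0$ and $x\in B_4$. Let $E(x)$ be the positive square root of the matrix $h(t_0,x)$. Define unit vectors and their scalar product by
\[
\theta=E^{-1}\xi/\rho,\qquad\vartheta=E^{-1}\psi_x,\qquad\mu(x,\xi,\omega)=\theta\cdot\vartheta=\rho_\xi\cdot\psi_x.
\]
Let $1+\Lambda^{-2}\le R\le2$. Since $1-\mu=|\theta-\vartheta|^2/2$, the first derivatives of $\mu$ are bounded by $C(1-\mu)^{1/2}\le C\Lambda(R-\mu)$. The higher ones are bounded by $C_\alpha\le C_\alpha\Lambda^2(R-\mu)$. It follows that
\be{denom}
(R-\mu)^{-1}\in S(\Lambda^2),\qquad\K(R,\mu)\in S(\Lambda^4),
\ee
derivatives with respect to $\omega$ included.

\begin{lemma}\label{lemma_dec}
Let $N=(n-1)(2n+6)+2$. There are pairs $(R^i,\omega^i)\in[1+\Lambda^{-2},2]\times S^{n-1}$, $1\le i\le i_*\le\Lambda^N$, depending only on $\Lambda$, with the following property. Set
\[
\sigma_i(x,\xi)=\K\big(R^i,\mu(x,\xi,\omega^i)\big)\big/\rho(t_0,x,\xi).
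\]
For each $e\in\mathcal H_r$ with $\|e\|_0=1$, there are real $a_i\in C_0^\infty(B_{r+1/\Lambda})$, $a_i\in S(\Lambda^N)$, such that $\sigma=\sum_ia_i(x)\sigma_i(x,\xi)$ satisfies
\be{dec}
\|e+\sigma\|_{k,\Lambda}\le C_k\big(\Lambda^{-k}\|e\|_k+\Lambda^{-1}\big)\quad\text{for all $k$.}
\ee
\end{lemma}

\begin{proof}
Write $e=\tilde e(x,\theta)/\rho$. For functions supported over $B_4$, the $H^k$ norms of $e$ and of $\tilde e$, the latter taken on $\R^n\times S^{n-1}$, are equivalent. Let $\Pi_\ell$ be the orthogonal projection onto the functions which have $x$-frequencies of length at most $\Lambda$ and are spherical harmonics of degree $\ell$ in $\theta$. Set $\Pi=\sum_{\ell\le\Lambda}\Pi_\ell$. Then
\[
\|(1-\Pi)\tilde e\|_{H^j}\le C_k\Lambda^{j-k}\|e\|_k,\qquad j\le k.
\]
By the Sobolev embedding in dimension $2n-1$, we have $\Pi_\ell\tilde e\in S(\Lambda^n)$ for $\ell\le\Lambda$. Choose $\eta\in C_0^\infty(B_{r+1/\Lambda})$ with $\eta=1$ on $B_r$ and $\eta\in S(1)$. Since $\tilde e-\eta\Pi\tilde e=\eta(1-\Pi)\tilde e$, we get
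\be{tail}
\|e-\rho^{-1}\eta\Pi\tilde e\|_{k,\Lambda}\le C_k\Lambda^{-k}\|e\|_k.
\ee

For large $\Lambda$, we have $R_\ell\ge1+\Lambda^{-2}$ for all $\ell\le\Lambda$. The definition of $\nu_\ell$ and the substitution $\vartheta=\vartheta(x,\omega)$ give
\[
\eta\Pi_\ell\tilde e(x,\theta)=\int_{S^{n-1}}\K(R_\ell,\mu)\,\frac{\eta(x)(\Pi_\ell\tilde e)(x,\vartheta)}{\nu_\ell(R_\ell)}\left|\det\frac{\partial\vartheta}{\partial\omega}\right|\d\omega.
\]
By Lemma~\ref{lemma_eig}, the factor multiplying $\K$ is a function of $(x,\omega)$ in $S(\Lambda^{2n-1})$. By \eqref{denom}, the whole integrand is in $S(\Lambda^{2n+3})$. Divide $S^{n-1}$ into $O(\Lambda^{(n-1)(2n+6)})$ sets of diameter at most $\Lambda^{-2n-6}$, and replace the integral by a Riemann sum. The error is in $S(\Lambda^{-2})$. Summing over $\ell\le\Lambda$, we write $-\rho^{-1}\eta\Pi\tilde e$ as a sum of at most $\Lambda^N$ terms $a_i\sigma_i$, up to an error in $S(\Lambda^{-1})$ supported over $B_4$. Together with \eqref{tail}, this proves \eqref{dec}.
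\end{proof}

\subsection{Construction of one layer}
Set
\be{param}
w=\Lambda^{-3N-7},\qquad W=i_*w,\qquad\lambda=w^{-3},\qquad t_1=t_0+W,
\ee
and $A=6(3N+7)$. We will use that
\be{ineq}
w\le W\le\Lambda^{-2N-7},\qquad\frac{\Lambda^2}{\lambda w}\le W,\qquad\eps\le\lambda^{-2}.
\ee
Fix real functions $\chi\in C_0^\infty((0,1))$ with $\int\chi^2=1$, and $\beta\in C_0^\infty(B_4)$ with $\beta=1$ on $B_3$. Put
\[
\chi_i(t)=\chi\Big(\frac{t-t_0}w-i+1\Big),\qquad\phi_i(t,x)=R^it-\psi(t_0,x,\omega^i).
\]
The $\chi_i$ have disjoint supports in $(t_0,t_1)$. With $a_i$ from Lemma~\ref{lemma_dec}, define
\be{bf}
b=\beta\sum_i\chi_i\cos\lambda\phi_i,\qquad F=\frac2w\sum_i\chi_ia_i\cos\lambda\phi_i,\qquad f=\eps^{-1}c^2F.
\ee
Then $t_1$ and $b$ depend only on $\Lambda$ and $t_0$, and \eqref{b_est}, \eqref{f_est} hold. We have
\[
X_c=X+\eps Y,\qquad Y=bH_\rho-\rho\,b_x\cdot\partial_\xi,
\]
and \eqref{transport} takes the form
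\be{transport2}
(X+\eps Y)u=\eps^{-1}F/\rho+bF/\rho.
\ee

We start with a rough estimate. Since $\eps\le\lambda^{-2}$, the derivatives of order $j\ge1$ of the coefficients of $X_c$ with respect to $(x,\xi)$ are $O(\lambda^{j-1})$. By Gronwall's inequality and induction on $j$, the same is true for its flow. Integrating along the flow, we see that if $X_cz=G$ and $z(t_0)=0$, then
\be{rough}
\sup_t\|z(t)\|_{C^k}\le C_k\lambda^k\sup_t\|G(t)\|_{C^k}.
\ee

For a better estimate, we use averaging. Extend the notation $a\in S(P)$ to functions depending on $t\in[t_0,t_1]$ by requiring
\[
|\partial_t^j\partial_{x,\xi}^\alpha a|\le C_{j\alpha}Pw^{-j}\Lambda^{|\alpha|}.
\]
If all derivatives of $a$ are uniformly bounded, then $a-a|_{t=t_0}\in S(W)$. This applies, for $x\in B_4$, to
\[
d_i:=X\phi_i=R^i-\rho_\xi(t,x,\xi)\cdot\psi_x(t_0,x,\omega^i),
\]
which equals $R^i-\mu$ at $t=t_0$. By \eqref{denom}, and since $W\Lambda^2$ is small,
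\be{di}
d_i^{-1}\in S(\Lambda^2),\qquad d_i^{-1}-d_i^{-1}|_{t=t_0}\in S(W\Lambda^4).
\ee

Denote by $\T(P)$ the class of the sums
\[
G=G_0+\sum_i\sum_{0<|m|\le m_*}\mathrm e^{\i m\lambda\phi_i}G_{im},
\]
where $m_*$ is uniformly bounded, $G_0,G_{im}\in S(P)$, and $G_{im}$ is supported over $\supp\chi_i\times\supp\beta$. We regard the decomposition as part of the data and call $G_0$ the mean of $G$. At most one $i$ contributes at any given $t$, so different phases are never multiplied. Thus $\T(P)\T(P')\subset\T(PP')$, and $Y$ maps $\T(P)$ to $\T(\lambda\Lambda P)$.

\begin{lemma}\label{lemma_av}
Let $G\in\T(P)$, $X_cz=G$, and $z(t_0)=0$. Then
\[
z(t_1,x,\xi)-\int_{t_0}^{t_1}G_0(t,x,\xi)\,\d t\in S(W^2\Lambda P).
\]
\end{lemma}

\begin{proof}
Define an approximate solution operator by
\[
QG=\int_{t_0}^tG_0\,\d t'+\sum_{i,m}\mathrm e^{\i m\lambda\phi_i}\frac{G_{im}}{\i m\lambda d_i}.
\]
By \eqref{ineq} and \eqref{di}, $QG\in\T(WP)$. The remainder $\mathcal RG=G-X_cQG$ is
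\[
\mathcal RG=-H_\rho\int_{t_0}^tG_0\,\d t'-\sum_{i,m}\mathrm e^{\i m\lambda\phi_i}X\Big(\frac{G_{im}}{\i m\lambda d_i}\Big)-\eps YQG.
\]
These three terms lie in $\T(W\Lambda P)$, $\T(\Lambda^2P/(\lambda w))$, and $\T(\eps\lambda\Lambda WP)$, respectively. By \eqref{ineq}, $\mathcal R$ maps $\T(P)$ to $\T(W\Lambda P)$.

For $q\ge1$, set $z_q=Q(1+\mathcal R+\dots+\mathcal R^{q-1})G$. Then $X_cz_q=G-\mathcal R^qG$ and $z_q(t_0)=0$. The oscillating terms vanish at $t=t_1$, hence
\be{zq}
z_q(t_1)-\int_{t_0}^{t_1}G_0\,\d t\in S(W^2\Lambda P).
\ee
On the other hand, \eqref{rough} yields
\be{zzq}
\sup_t\|(z-z_q)(t)\|_{C^k}\le C_{kq}\lambda^{2k}(W\Lambda)^qP.
\ee
Here $W\Lambda\le\Lambda^{-1}$, and $\lambda$ and $1/W$ are bounded by fixed powers of $\Lambda$. Given $k$, we can therefore choose $q$ so that the right-hand side of \eqref{zzq} is at most $C_kW^2\Lambda P$. With \eqref{zq}, this gives the required bound for the derivatives of order up to $k$.
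\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr_layer}]
Let $\Phi$ be the flow of $X_c$ from time $t_1$ back to time $t_0$. Define $v$ and $z$ by
\[
Xv=F/\rho,\qquad X_cz=bF/\rho-Yv,\qquad v(t_0)=z(t_0)=0.
\]
Then $\eps^{-1}v+z$ solves \eqref{transport2}, so $u(t_1)=e\circ\Phi+\eps^{-1}v(t_1)+z(t_1)$. The speed of propagation is bounded and $W\ll1/\Lambda$. Thus each of these terms, and also $\sigma\circ\Phi$, belongs to $\mathcal H_{r+2/\Lambda}$. We write
\be{split}
u(t_1)=(e+\sigma)\circ\Phi+(\sigma-\sigma\circ\Phi)+\eps^{-1}v(t_1)+(z(t_1)-\sigma)
\ee
and estimate the terms in this order.

\emph{The flow.} Let $y$ be one of the coordinates $x^j$, $\xi_j$. Then $y\circ\Phi-y$ is the value at $t_1$ of the solution with zero initial value and source $-X_cy\in\T(1)$. By Lemma~\ref{lemma_av}, $\Phi-\mathrm{Id}\in S(W)$. In particular, $|\partial^\alpha\Phi|\le C_\alpha\Lambda^{|\alpha|-1}$ for $|\alpha|\ge1$. Also, $\Phi$ is homogeneous and symplectic, hence volume preserving. The chain rule gives
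\be{comp}
\|(e+\sigma)\circ\Phi\|_{k,\Lambda}\le C_k\|e+\sigma\|_{k,\Lambda}.
\ee
Since $\sigma\in S(\Lambda^{2N+4})$, Taylor's formula gives
\be{comp2}
\sigma-\sigma\circ\Phi\in S(W\Lambda^{2N+5})\subset S(\Lambda^{-1}).
\ee

\emph{The non-resonant term.} From now on, $P=\Lambda^N/w$. The source $F/\rho\in\T(P)$ has zero mean. Apply to it the construction in the proof of Lemma~\ref{lemma_av}, with $\eps=0$, and call the approximate solutions $v_q$. When $\eps=0$, the operators $Q$ and $\mathcal R$ preserve the property of having zero mean. On such sums they gain the factors $\Lambda^2/\lambda$ and $\Lambda^2/(\lambda w)\le W$, respectively. Hence $v_q(t_1)=0$, and
\be{vq}
v_q-\frac2w\sum_i\chi_ia_i\frac{\sin\lambda\phi_i}{\lambda D_i}\in\T(W\Lambda^2P/\lambda),\qquad D_i:=\rho d_i.
\ee
Since $q$ is arbitrary, \eqref{zzq} shows that
\be{v}
\|v(t_1)\|_{k,\Lambda}\le m_k(\Lambda)=O(\Lambda^{-\infty}),
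\ee
uniformly in $t_0$, $r$ and $e$. Note that $v$ does not depend on $\eps$.

\emph{The resonant term.} Let $G=bF/\rho-Yv_q$, and insert \eqref{vq}. The remainder in \eqref{vq} contributes a term in $\T(W\Lambda^3P)$. So do the terms in which $H_\rho$ falls on $a_i/D_i$, because $1/\lambda\le W$. Since $\beta=1$ near $\supp a_i$, we obtain, modulo $\T(W\Lambda^3P)$,
\[
G\equiv\frac2w\sum_i\chi_i^2a_i\left[\Big(\frac1\rho-\frac{H_\rho\phi_i}{D_i}\Big)\cos^2\lambda\phi_i+\frac{\rho\,\partial_x\phi_i\cdot\partial_\xi D_i}{D_i^2}\sin^2\lambda\phi_i\right].
\]
The mean of the right-hand side is $w^{-1}\sum_i\chi_i^2a_i\tilde\sigma_i$, where
\[
\tilde\sigma_i=\frac1\rho-\frac{H_\rho\phi_i}{D_i}+\frac{\rho\,\partial_x\phi_i\cdot\partial_\xi D_i}{D_i^2}.
\]
At $t=t_0$, we have $H_\rho\phi_i=-\mu$ and $D_i=\rho(R^i-\mu)=R^i\rho-h^{-1}(\xi,\psi_x)$. As $\partial_x\phi_i=-\psi_x$ is a unit covector, $\partial_x\phi_i\cdot\partial_\xi D_i=1-R^i\mu$ there. Thus
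\[
\tilde\sigma_i|_{t=t_0}=\frac1\rho\left(1+\frac\mu{R^i-\mu}+\frac{1-R^i\mu}{(R^i-\mu)^2}\right)=\frac{\K(R^i,\mu)}\rho=\sigma_i.
\]
The coefficients of $\cos^2\lambda\phi_i$ and $\sin^2\lambda\phi_i$ in the square bracket are polynomials of degree at most two in $d_i^{-1}$, whose coefficients have uniformly bounded derivatives. By \eqref{di}, $G\in\T(\Lambda^4P)$ and $\tilde\sigma_i-\sigma_i\in S(W\Lambda^6)$. Therefore,
\[
G_0-\frac1w\sum_i\chi_i^2a_i\sigma_i\in S(W\Lambda^6P).
\]
Now apply Lemma~\ref{lemma_av} to $G$, and use that $\int\chi_i^2\,\d t=w$. The source of $z$ differs from $G$ by $Y(v_q-v)$. By \eqref{zzq} and \eqref{rough}, the effect of this difference on any given $C^k$ norm is smaller than any given power of $1/\Lambda$ if $q$ is large. We conclude that
\be{z}
z(t_1)-\sigma\in S(W^2\Lambda^6P)\subset S(\Lambda^{-1}),
\ee
since $W^2\Lambda^6P=i_*^2w\Lambda^{N+6}\le\Lambda^{-1}$ by \eqref{param}.

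Estimate \eqref{u_est} follows by inserting \eqref{dec}, \eqref{comp}, \eqref{comp2}, \eqref{v} and \eqref{z} in \eqref{split}.
\end{proof}

\subsection{Proofs of the results for smooth metrics}

\begin{proof}[Proof of Theorem~\ref{thm_smooth}]
The function $c-1$ will be supported in the fixed box of section~\ref{sec_setup}. So it is enough to make it arbitrarily small in a prescribed norm $C^{k_0}$.

Let $\Lambda_j=j!$. Call a non-negative sequence \emph{rapid} if it is $O(\Lambda_j^{-q})$ for every $q$. Given countably many rapid sequences $\alpha^{(k)}$, there is a positive rapid sequence that dominates each of them up to a constant factor. One can take
\be{dom}
\mathrm e^{-\Lambda_j}+\sum_k\frac{2^{-k}\alpha_j^{(k)}}{1+\sup_l\Lambda_l^k\alpha_l^{(k)}}.
\ee
In particular, there is a positive rapid sequence $\delta_j$ with $\Lambda_jm_k(\Lambda_j)\le C_k\delta_j$ for all $k$, after enlarging the constants $C_k$. Put $A'=A(k_0+1)$, and choose $j_0$ so large that
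\[
\Lambda_{j_0}\ge\Lambda_0,\qquad\sum_{j\ge j_0}\Lambda_j^{-1}\le T/2,\qquad\delta_j\le\Lambda_j^{-A'}\quad\text{for $j\ge j_0$}.
\]
Starting from $t_{j_0}=0$, apply the first part of Proposition~\ref{pr_layer} with $\Lambda=\Lambda_j$, $j\ge j_0$. We get consecutive intervals $[t_j,t_{j+1}]$ and functions $b_j$, with $t_j\to t_\infty\le T/2$. Call a sequence $\eps_j$ \emph{admissible} if
\[
\delta_j\le\eps_j\le\Lambda_j^{-A'},\qquad j\ge j_0.
\]

Fix a real $f_*\in C_0^\infty((-T,0)\times B_{1/2})$. Solve $Xu=f_*/\rho$ with $u(-T)=0$, and let $e_{j_0}=u(0)\in\mathcal H_1$. Given an admissible sequence, we apply the second part of the proposition repeatedly. From $e_j$ and $\eps_j$, it produces $f_j$ and $e_{j+1}=u(t_{j+1})$. The radii of the supports stay at most $1+2\sum\Lambda_j^{-1}\le2$, as required.

Fix $k$ and set $y_j=\|e_j\|_{k,\Lambda_{j-1}}$. Then $\|e_j\|_0\le y_j$ and $\Lambda_j^{-k}\|e_j\|_k\le j^{-k}y_j$. Also, $\eps_j^{-1}m_k(\Lambda_j)\le C_k/\Lambda_j$. By \eqref{u_est},
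\[
y_{j+1}\le2C_k\big(j^{-k}+1/j!\big)y_j\le C_k'j^{-k}y_j.
\]
Hence $y_j\le C(C_k')^j\Lambda_{j-1}^{-k}=O(\Lambda_j^{1-k})$. The constants depend on $k$, $j_0$ and $f_*$, but not on the admissible sequence. As $k$ is arbitrary, $\|e_j\|_0$ is bounded by a rapid sequence which is the same for all admissible choices of $\eps_j$.

Now let $f_*$ run through a countably infinite, linearly independent family. By \eqref{dom}, there is one rapid sequence $\delta_j'$ such that $\|e_j\|_0\le C(f_*)\delta_j'$ for every member of the family and every admissible sequence. We make the admissible choice
\[
\eps_j=\min\Big(\Lambda_j^{-A'},\ \delta_j+\sqrt{\delta_j'}\Big).
\]
For large $j$, the minimum equals its second entry. Thus both $\eps_j$ and $\eps_j^{-1}\|e_j\|_0$ are rapid. By \eqref{b_est} and \eqref{f_est}, the series
\[
c=1+\sum_{j\ge j_0}\eps_jb_j,\qquad f=f_*+\sum_{j\ge j_0}f_j
\]
converge in every $C^k$. Moreover, $\|c-1\|_{C^{k_0}}\le C_{k_0}\sum_{j\ge j_0}\Lambda_j^{-A}$, which is as small as we wish if $j_0$ is large. The function $c$ is the same for all members of the family. By \eqref{bf} and Lemma~\ref{lemma_dec}, $f$ has compact support in $(-T,T)\times B_3$.

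Let $u$ be the solution of \eqref{transport} with these $c$ and $f$, and with $u(-T)=0$. It is smooth, and $u(t_j)=e_j$ by construction. Since $\|e_j\|_0\to0$, we have $u(t_\infty)=0$. There is no source after $t_\infty$, so $u(T)=0$. As explained in section~\ref{sec_setup}, this means that $L_{\tilde g}f=0$. Finally, $f=f_*$ for $t<0$, so the functions $f$ obtained in this way are linearly independent.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
By the stability of global hyperbolicity \cite{BM}, for each $g\in\mathcal G$ there is a globally hyperbolic metric $\bar g$ with strictly wider light cones. The metrics with cones strictly inside those of $\bar g$ form a neighborhood $\mathcal N$ of $g$. A splitting $M=\R\times\Sigma$ for $\bar g$ provides spacelike Cauchy surfaces for all of them. Any two Cauchy surfaces of $g$ are homeomorphic, so $\Sigma$ is not compact and $\mathcal N\subset\mathcal G$. Thus $\mathcal G$ is open, and the second statement follows from Theorem~\ref{thm_smooth}.

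Fix an analytic structure on $M$. The space $\mathcal G$ is a Baire space, and the analytic metrics are dense in it, see \cite[Chapter~2, Sections~4 and 5]{Hirsch}. For a compact $K\subset M$, an integer $m\ge1$, and a test density $\varphi$, let $Z(K,m,\varphi)$ be the set of all $g\in\mathcal G$ for which there is an $f$ with
\[
\supp f\subset K,\qquad\|f\|_{H^{-m}}\le m,\qquad\langle f,\varphi\rangle=1,\qquad L_gf=0.
\]
Here the Sobolev norms are fixed independently of $g$, and decrease with $m$. Let $K$ run through an exhaustion of $M$, and $\varphi$ through a countable dense family. The union of the resulting countably many sets $Z$ is exactly the set of the metrics for which injectivity on $\mathcal E'(M)$ fails. By Theorem~\ref{thm_inj}, none of these sets contains an analytic metric. It remains to show that they are closed.

Let $g$ be in the closure of $Z(K,m,\varphi)$. Then there are $g_j\in\mathcal N\cap Z(K,m,\varphi)$ converging to $g$ in $C^\infty$ on compact sets. A subsequence of the corresponding $f_j$ converges weakly in $H^{-m}$ to an $f$ that satisfies the first three conditions. Parameterize the null geodesics of all metrics in $\mathcal N$ by $T^*\Sigma\setminus0$, and let $a$ be a test density on that space. The transposed transforms $L_{g_j}'a$ are smooth. They converge to $L_g'a$ in $C^\infty$ near $K$, because the geodesic flows converge smoothly on compact sets of initial data and bounded intervals of $t$. Hence
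\[
\langle L_gf,a\rangle=\lim_j\langle f_j,L_{g_j}'a\rangle=0,
\]
and $g\in Z(K,m,\varphi)$.
\end{proof}

\end{document}
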